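\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ud}{\,\mathrm{d}}

\title{Prime Geodesic Theorem for Arithmetic Compact Surfaces: Beyond the Luo--Sarnak Bound}
\author{Claude}
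\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the prime geodesic theorem with exponent $127/184$ for all congruence subgroups of indefinite division quaternion algebras over $\Q$, and for the modular group. The zero-free half-plane $\Re s>7/8$ lowers the exponent to $51/74$. The gain comes from a new bound for sums of the Kloosterman sums $S(k^2,1;q)$, obtained from a bilinear form in Farey fractions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The prime closed geodesics attached to a lattice $\Gamma<\PSL_2(\R)$ correspond to its primitive hyperbolic classes $[\gamma_0]$, and have lengths $\log N(\gamma_0)$. They are counted by
$$ \pi_\Gamma(x):=\sum_{N(\gamma_0)\le x}1,\qquad \Psi_\Gamma(x):=\sum_{k\ge1}\ \sum_{N(\gamma_0)^k\le x}\log N(\gamma_0). $$
The function $\Psi_\Gamma$ of \cite{TWYY} differs from this one by $O(\log x)$. We call $\eta$ an \emph{exponent} for $\Gamma$ if for every $\epsilon>0$
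$$ \pi_\Gamma(x)=\mathrm{Li}(x)+O_{\Gamma,\epsilon}(x^{\eta+\epsilon}),\qquad \Psi_\Gamma(x)=x+O_{\Gamma,\epsilon}(x^{\eta+\epsilon}). $$
For congruence groups the Selberg trace formula gives $\eta=3/4$, and one expects $\eta=1/2$.

For $\PSL_2(\Z)$ the exponent was lowered to $35/48$ by Iwaniec \cite{Iw}, to $7/10$ by Luo--Sarnak \cite{LS}, to $71/102$ by Cai \cite{Cai}, to $25/36$ by Soundararajan--Young \cite{SY}, and to $9/13=0.69230\ldots$ by Kaneko \cite{Ka}. In the co-compact case, $7/10$ was obtained by Koyama \cite{Ko} for maximal orders, and by Tang--Wu--Yang--Yang \cite{TWYY} for principal congruence subgroups. Acosta Reche then treated all congruence subgroups, first with $25/36$ \cite{AR1,AR2} and later with an exponent close to $0.69359$ \cite{AR3}. In an appendix to \cite{AR3} he notes that the zero-free half-plane $\Re s>7/8$ of \cite{OAI} yields $29/42=0.69047\ldots$. The refinements of that half-plane in \cite{Liu,XS} lower this number by less than $10^{-5}$.

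We pass $29/42$ without using any zero-free half-plane, and go further with one. Let $\mathcal{O}$ be a maximal order in an indefinite division quaternion algebra over $\Q$, and let $\mathcal{O}^1$ be its group of elements of reduced norm $1$. By a congruence subgroup we mean a subgroup of $\mathcal{O}^1$ containing $-1$ and $\mathcal{O}^1\cap(1+n\mathcal{O})$ for some $n\ge1$. This includes the groups $\Gamma_{\mathcal{D}}(\mathfrak{N})$ of \cite{TWYY}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a congruence subgroup of $\mathcal{O}^1$, or the modular group.

\noindent (1) The number $127/184=0.69021\ldots$ is an exponent for $\Gamma$.

\noindent (2) Admit the main theorem of \cite{OAI}, that no Dirichlet $L$-function has a zero with $\Re s>7/8$. Then $51/74=0.68918\ldots$ is an exponent for $\Gamma$.
\end{theorem}

The exponents of \cite{SY,Ka,AR3} all rest on the Luo--Sarnak bound, and differ in how they treat short sums over traces. We improve on the Luo--Sarnak bound itself, in its geometric form. Put $X=x^{1/2}$. Poisson summation over $H=X/T$ consecutive traces leads to the sums
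$$ \frac{1}{KQ}\sum_{k\asymp K}\sum_{q\asymp Q}S(k^2,1;q)\,e\Big(\frac{kX}{q}\Big),\qquad K=\frac QH . $$
Weil's bound gives $Q^{1/2}$ and spectral theory gives $TK^{-1/2}$. The two meet at the Luo--Sarnak value $(XT)^{1/4}$. In Proposition \ref{prop:kl} we obtain $X^{5/16}T^{1/8}$, which is smaller for $T>X^{1/2}$. The proof has two steps. In \S3 we replace $S(k^2,1;q)$ by $S(k^2,n;q)$, average the square of the sum over $n$, and turn the off-diagonal terms into a bilinear form in Farey fractions. In \S2 we improve the $L^2$ bound for that form, using that the fractions are sparse at the scale on which its kernel oscillates. Averaging over $n$ and applying Poisson summation is in the tradition of \cite{DI}. The sum in Lemma \ref{lem:off} is a discrete relative of the trilinear oscillatory integrals of \cite{CLTT,Li}. In \S4 the reduction to the split case is that of \cite{TWYY,AR2}, the use of Zagier's series follows \cite{By,SY}, and the sixth moment is Kaneko's idea.

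We fall short of the exponent $2/3$, which follows from the Lindel\"of hypothesis for Dirichlet $L$-functions \cite{SY,AR1,AR2}. A proof of the Riemann hypothesis for these $L$-functions was announced very recently, in the form of a Lean library \cite{Al}. We have not examined it and do not use it. It would give $2/3$ and so supersede the exponents in Theorem \ref{thm:main}, although that argument does not give Proposition \ref{prop:kl}, whose coefficients are arbitrary. By the method of \S4, the exponent $2/3$ would also follow from the next statement, which we could not prove.

\begin{conjecture}
The sum \eqref{eq:S} is $O(X^{1/3+\epsilon}KQ)$ whenever $H\le X^{2/3}$ and $Q\le H^2$.
\end{conjecture}

\section{A Bilinear Form in Farey Fractions}

\subsection{Statement of the Estimate}

We write $e(z)=e^{2\pi iz}$. The relation $A\asymp B$ includes positivity. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for all $A$. A smooth function is \emph{tame} if each of its derivatives is bounded uniformly in all parameters. A \emph{weight} is a tame function supported in a fixed compact subset of $(0,\infty)^n$. We use three standard facts.
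\begin{itemize}
\item[(i)] If the real numbers $\lambda_j$ are $g$ apart, then $\int_I|\sum c_je(\lambda_j\xi)|^2\ud\xi\ll(|I|+g^{-1})\sum|c_j|^2$ for any interval $I$.
\item[(ii)] The variables of a tame function with bounded support can be separated by a Fourier series, whose coefficients decay rapidly and uniformly.
\item[(iii)] Stationary phase with parameters \cite[\S7.7]{Ho2}. Let $V(y,z)$ be a weight, with $y\in\R^n$. Let $f(y,z)$ be real and tame, with at most one critical point $y(z)$, uniformly non-degenerate. Then $\int Ve(\lambda f)\ud y=\lambda^{-n/2}V_1(z)e(\lambda f(y(z),z))+O_A(\lambda^{-A})$ for a weight $V_1$.
\end{itemize}

Fix an integer $N\ge1$. Let $T$ be large, $1\ll K\ll T$ and $1\ll U,C\le T^{O(1)}$. Put
$$ \Delta:=C/U^2,\qquad J:=\lceil\Delta\rceil,\qquad D:=K^2/T, $$
and let $Z\asymp K^2/C$, so that $D\asymp CZ/T$. Let $\cF$ be a set of reduced fractions $w=v/u$ with $u\asymp U$, lying in an interval of length $O(J)$. Then $|\cF|\ll JU^2$, and the numbers $w/\Delta$ are $\gg1/C$ apart. To $w\in\cF$ and an integer $k\asymp K$ we attach
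$$ s=s(w,k):=\Big(\frac{kU}{Ku}\Big)^{1/2},\qquad \alpha(w,k):=c_w\,\alpha_{w,k}\,e\Big(\frac{k^2a_w}{N^2u}\Big). $$
Here $a_w$ is an integer with $a_wv\equiv1\pmod u$, and $|c_w|,|\alpha_{w,k}|\le1$. We assume that only $O(1)$ different sequences $(\alpha_{w,k})_k$ occur as $w$ varies. For fixed $w$ the numbers $s$ are $\gg1/K\gg1/T$ apart.

For arbitrary $|\beta(w',k')|\le1$, a weight $V$ and a real tame function $R$, define
\begin{align*}
\cB&:=\sum_{w,w'\in\cF}\ \sum_{k,k'\asymp K}\alpha(w,k)\beta(w',k')V(s,s',d)\,e(\Phi(s,s',d)),\qquad d:=\frac{w-w'}{\Delta},\\
\Phi(s,s',d)&:=T\,\frac{s-s'}{\sqrt d}-Z\,\frac{(s-s')(s^3-s'^3)}{d}+\frac{Z^2}{T}R(s,s',d).
\end{align*}
Finally put $\delta(\theta):=\min\big(\theta,(\theta/Z)^{1/3},U/K\big)$.

\begin{proposition}\label{prop:bil}
(1) If $Z\le T^{99/100}$, then $\cB\ll JU^2K(T+C)$.

\noindent (2) Suppose that
\begin{equation}\label{eq:hyp}
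Z^2\ll T,\qquad K\ll UZ,\qquad 1/Z\ll C/T\ll\theta\le T^{-1/100}.
\end{equation}
Then
$$ \cB\ll T^\epsilon JU^2K\Big(\frac{CT}{\theta}\Big)^{1/2}\Big(1+\frac{D\theta^3}{\delta(\theta)}\Big)^{1/4}. $$
\end{proposition}

\subsection{Correlations of Two Fractions}

Fix a real smooth function $\phi$ of integral $1$, supported in a sufficiently small neighbourhood of $0$. For $\delta>0$ put
\begin{align*}
\Theta_w(y,\xi,z)&:=\sum_k\alpha(w,k)\,\phi\Big(\frac{s-y}{\delta}\Big)e(\xi s+zs^2),\\
\cM_\delta(w)&:=\frac1{ZT}\int_{|z|\ll Z}\int_{|\xi|\ll T}\int_\R|\Theta_w(y,\xi,z)|^4\ud y\ud\xi\ud z .
\end{align*}
The special shape of $\alpha$ is used only in the next lemma.

\begin{lemma}\label{lem:four}
If $1\ll K\delta\ll U$, then $\sum_{w\in\cF}\cM_\delta(w)\ll T^\epsilon JU^2(K\delta)^2$.
\end{lemma}
\begin{proof}
We may restrict $w$ to a unit interval and fix the sequence $(\alpha_{w,k})_k$. Then $u$ and $a_w \bmod u$ determine $w$. By positivity we extend the sum to all $a_w\bmod N^2u$, and majorize the range of $\xi$ by a Fej\'er kernel. Expanding the fourth power gives $O(U\delta)$ times the number of $(u,k_1,\dots,k_4)$ with
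$$ k_i-k_j\ll K\delta,\qquad u\mid n:=k_1^2+k_2^2-k_3^2-k_4^2,\qquad \sqrt{k_1}+\sqrt{k_2}-\sqrt{k_3}-\sqrt{k_4}\ll\sqrt K/T . $$
If $n\ne0$, then $k_1,k_2,k_3$ leave $O(1)$ choices for $k_4$ and $O(T^\epsilon)$ for $u$. This gives $O(T^\epsilon K(K\delta)^2)$ tuples. If $n=0$, then either $k_1=k_3$ and $k_2=k_4$, or $(k_1,k_3)$ leaves $O(T^\epsilon)$ choices for $(k_2,k_4)$. This gives $O(T^\epsilon UK^2\delta)$ tuples, which dominates since $K\delta\ll U$.
\end{proof}

In the next two lemmas we assume \eqref{eq:hyp}. Then $e(Z^2R/T)$ can be absorbed in $V$, so we take $R=0$. Let $\phi_1(x):=\int\phi(x+y)\phi(y)\ud y$. For $w_1,w_2\in\cF$ define
\begin{align*}
\cC(w_1,w_2)&:=\sum_{w'\in\cF}\sum_{k_1,k_2}\alpha(w_1,k_1)\overline{\alpha(w_2,k_2)}\,I(s_1,s_2),\\
I(s_1,s_2)&:=\phi_1\Big(\frac{s_1-s_2}{\theta}\Big)\int V(s_1,s',d_1)\overline{V(s_2,s',d_2)}\,e\big(\Phi(s_1,s',d_1)-\Phi(s_2,s',d_2)\big)\ud s',
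\end{align*}
where $s_i=s(w_i,k_i)$ and $d_i=(w_i-w')/\Delta$. We write
$$ m:=\tfrac12(s_1+s_2),\qquad \tau:=s_1-s_2,\qquad d:=d_1,\qquad A_{w'}:=Td^{-1/2}. $$
For fixed $w_1$, only $O(C)$ fractions $w'$ contribute. Their $A_{w'}$ are $\asymp T$ and $\gg T/C$ apart.

\begin{lemma}\label{lem:diag}
We have $\cC(w,w)\ll CK$.
\end{lemma}
\begin{proof}
Write $I=e(\tau A_{w'})G(m,\tau)$. The phase in $G$ is $Z\tau$ times a tame function whose $s'$-derivative is $\asymp1$. As $1/\theta\ll Z$, integration by parts gives $\partial_m^i\partial_\tau^jG\ll Z^j(1+Z|\tau|)^{-2}$. Hence
$$ G=\iint\widehat G(\xi,\xi')e(\xi\tau+\xi'm)\ud\xi\ud\xi',\qquad \widehat G\ll Z^{-1}(1+|\xi|/Z)^{-2}(1+|\xi'|)^{-4}. $$
Put $\Theta(\xi):=\sum_k\alpha(w,k)e(\xi s)$. Using $T/C\ll Z$ and then (i), we get
$$ \cC(w,w)\ll\int|\Theta(\xi)|^2\sum_{w'}\frac1Z\Big(1+\frac{|\xi-A_{w'}|}{Z}\Big)^{-2}\ud\xi\ll\frac CT\int\frac{|\Theta(\xi)|^2\ud\xi}{(1+|\xi|/T)^{2}}\ll CK. \qedhere $$
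\end{proof}

For $w_1<w_2$ put $g:=(w_2-w_1)/\Delta$ and $\theta_1:=Tg/Z$. The spacing of $\cF$ gives $\theta_1\gg1/D$.

\begin{lemma}\label{lem:off}
The sum $\cC(w_1,w_2)$ is negligible unless $\theta_1\ll\theta$. In that case, for $\delta\asymp\delta(\theta_1)$ we have, up to a negligible term,
$$ \cC(w_1,w_2)\ll T^\epsilon C\Big(\frac{\theta}{D\delta^3}\Big)^{1/2}\big(\cM_\delta(w_1)+\cM_\delta(w_2)\big)^{1/2}. $$
\end{lemma}
\begin{proof}
We first evaluate $I$. The $s'$-derivative of its phase is $-T(d^{-1/2}-(d+g)^{-1/2})+O(Z(\theta+g))$, and the higher derivatives are $O(Z(\theta+g))$. Since $Tg\gg T/C\gg T^{1/100}$, the first assertion follows by integration by parts. From now on $g\ll Z/T$, so $Zg\ll1$ and $Tg^2\ll1$. Up to a tame function the phase is therefore
$$ \tau A_{w'}+\frac Zd\Big(b(s_2-s')-(s_1^4-s_2^4)+(s_1^3-s_2^3)s'+\tau s'^3\Big),\qquad b:=\frac{\theta_1}{2\sqrt d}. $$
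The integral is negligible unless $\tau\asymp\theta_1$. The critical point $s'=r$ is given by $r^2=b/(3\tau)-m^2-\tau^2/12$. By (iii) we have, up to a negligible term,
$$ I=\frac{V_1(m,\tau/\theta_1,d)}{(Z\theta_1)^{1/2}}\,e\big(\tau A_{w'}+\Omega(m,\tau,d)\big),\qquad \Omega:=\frac Zd\Big(b\big(m-\tfrac\tau2\big)-4m^3\tau-m\tau^3-2\tau r^3\Big), $$
where $V_1$ is a weight supported where $r\asymp1$. In that region
\begin{equation}\label{eq:Om}
\partial_m^i\partial_\tau^j\partial_d^l\,\Omega\ll Z\theta_1^{1-j},\qquad -\partial_m\partial_\tau^2\,\Omega\asymp Z/\theta_1 .
\end{equation}
For the second relation, note that $\partial_m\Omega=(Z/d)(b-12m^2\tau-\tau^3+6m\tau r)$. The function $(\tau r)^2=b\tau/3-m^2\tau^2-\tau^4/12$ has second $\tau$-derivative at most $-2m^2$, whence $\partial_\tau^2(\tau r)\le-m^2/(\tau r)$.

Next we localize. By \eqref{eq:hyp} we have $1/\theta_1\ll D\ll Z$ and $1/\delta\ll Z$. Split the range of $d$ into intervals $W=[d_W,d_W+1/Z)$. On $W$ we may replace $\Omega(m,\tau,d)$ by $\Omega(m,\tau,d_W)$, as the difference is tame in $(m,\tau/\theta_1,Z(d-d_W))$. Insert
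$$ 1=\delta^{-2}\iint\phi(\sigma_1/\delta)\phi(\sigma_2/\delta)\ud y_1\ud y_2,\qquad\sigma_i:=s_i-y_i, $$
and let $(m_0,\tau_0)$ be the value of $(m,\tau)$ at $(y_1,y_2)$. On this box, the derivatives of $\Omega(m,\tau,d_W)-\Omega(m_0,\tau,d_W)$ of order $n\ge3$ are $O(Z\theta_1^{2-n})=O(\delta^{-n})$. We also have
$$ (m-m_0)(\tau-\tau_0)=\tfrac12(\sigma_1^2-\sigma_2^2),\qquad (m-m_0)^2=\tfrac12(\sigma_1^2+\sigma_2^2)-\tfrac14(\tau-\tau_0)^2 . $$
So Taylor's formula gives, up to a tame function of $(\sigma_1/\delta,\sigma_2/\delta)$,
$$ \Omega(m,\tau,d_W)=h(\tau)+\Omega_m\sigma_1+z_1\sigma_1^2-z_2\sigma_2^2,\qquad z_{1},z_2:=\tfrac12\Omega_{m\tau}\pm\tfrac14\Omega_{mm}. $$
Here the derivatives of $\Omega$ are taken at $(m_0,\tau_0,d_W)$, and $h^{(n)}\ll Z^n$ for $n\ge1$. Since $\theta_1=o(1)$, \eqref{eq:Om} shows that $z_i\ll Z$ and that
\begin{equation}\label{eq:chirp}
\partial z_1/\partial y_2\asymp Z/\theta_1,\qquad -\partial z_2/\partial y_1\asymp Z/\theta_1 .
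\end{equation}

The remaining amplitude is tame in $(\sigma_1/\delta,\sigma_2/\delta,Z(d-d_W))$. We separate it by (ii) and fix a Fourier mode, which we may take of size at most $T^\epsilon$. For given $W,y_1,y_2$, the variables $s_1$ and $s_2$ are now coupled only through
$$ \mu(\tau):=\phi_0\Big(\frac{\tau-\tau_0}{\delta}\Big)e(h(\tau))E_W(\tau),\qquad E_W(\tau):=\sum_{w':\,d\in W}c'_{w'}e(\tau A_{w'}). $$
Here $\phi_0$ is a fixed cutoff, and the $c'_{w'}$ have modulus $1$ and do not depend on $y_1,y_2$. As $Z\ll T/Z$, the Fourier transform of $\mu$ is negligible outside an interval of length $O(T^{1+\epsilon}/Z)$ about $Td_W^{-1/2}$. The phases linear in $s_1$ or $s_2$ shift frequencies by $O(T^\epsilon Z)$ only. By Fourier inversion, Cauchy--Schwarz and Plancherel, the sum over $w',k_1,k_2$ is thus
$$ \ll\|\mu\|_2\Big(\sum_{i=1,2}\int_{\Xi_W}|\Theta_{w_i}(y_i,\xi,z_i)|^4\ud\xi\Big)^{1/2}, $$
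where $\Xi_W$ is again an interval of length $O(T^{1+\epsilon}/Z)$ about $Td_W^{-1/2}$.

It remains to sum over $W$ and integrate over $y_1,y_2$. By (i) and $C/T\ll\theta$,
$$ \sum_W\iint\|\mu\|_2^2\ud y_1\ud y_2\ll\delta\sum_W\int_{|\tau|\ll\theta}|E_W(\tau)|^2\ud\tau\ll\delta\theta C . $$
The intervals $\Xi_W$ lie in $|\xi|\ll T$ and overlap $O(T^\epsilon)$ times. For each $W$ we use \eqref{eq:chirp} to replace the variable $y_{3-i}$ by $z_i$, and get
$$ \sum_W\iint\int_{\Xi_W}|\Theta_{w_i}(y_i,\xi,z_i)|^4\ud\xi\ud y_1\ud y_2\ll T^{1+\epsilon}\theta_1\cM_\delta(w_i). $$
By Cauchy--Schwarz, $\cC(w_1,w_2)\ll T^\epsilon(Z\theta_1)^{-1/2}\delta^{-2}(\delta\theta C\cdot T\theta_1)^{1/2}(\cM_\delta(w_1)+\cM_\delta(w_2))^{1/2}$. This is the stated bound, because $T/Z\asymp C/D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
We pass from sums to integrals by the identity
\begin{equation}\label{eq:sob}
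F(x_0)=T\int_{x_0}^{x_0+1/T}\big(F(x)-(x_0+T^{-1}-x)F'(x)\big)\ud x .
\end{equation}
Applying $T^{-1}\partial$ to the kernel $Ve(\Phi)$, in any variable, only changes the weight $V$.

(1) Restrict $w/\Delta$ and $w'/\Delta$ to unit intervals; each such interval interacts with $O(1)$ others. The mixed Hessian of $\Phi/T$ in $(s,w/\Delta)$ and $(s',w'/\Delta)$ has determinant $-\frac14d^{-3}+o(1)$. By H\"ormander's theorem \cite{Ho1}, the kernel defines an operator of norm $O(1/T)$ on $L^2(\R^2)$. Using \eqref{eq:sob} in all four variables replaces each point $(s,w/\Delta)$ by a function bounded by $T^2$ on a square of side $1/T$. These squares overlap $O(1+C/T)$ times. Hence $\cB\ll(T+C)\|\alpha\|_2\|\beta\|_2$, as required.

(2) Apply Cauchy--Schwarz in $(w',k')$, and then \eqref{eq:sob} in $s'$. In the inner sum insert $1=\theta^{-1}\int\phi((s-y)/\theta)\ud y$, and apply Cauchy--Schwarz in $y$. After a change of $V$ this gives
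$$ |\cB|^2\ll JU^2K\cdot\frac T\theta\sum_{w_1,w_2\in\cF}|\cC(w_1,w_2)| . $$
By Lemma \ref{lem:diag}, the terms $w_1=w_2$ contribute $O(JU^2CK)$ to the sum. For the others we may assume $w_1<w_2$, and restrict $\theta_1$ to a dyadic range with $1/D\ll\theta_1\ll\theta$. Each fraction then lies in $O(D\theta_1)$ pairs. Since $\theta_1\gg1/K$ and $Z\ll K^2$, the number $\delta\asymp\delta(\theta_1)$ satisfies $1\ll K\delta\ll U$. By Lemmas \ref{lem:off} and \ref{lem:four} the range contributes
$$ \ll T^\epsilon C\Big(\frac{\theta}{D\delta^3}\Big)^{1/2}D\theta_1\cdot JU^2K\delta\ll T^\epsilon JU^2CK\Big(\frac{D\theta\,\theta_1^2}{\delta(\theta_1)}\Big)^{1/2}. $$
The result follows, as $\theta_1^2/\delta(\theta_1)$ is increasing.
\end{proof}

\section{Sums of Kloosterman Sums}

Fix integers $N\ge1$ and $b$, a function $\omega$ on $\Z/N\Z$, and a weight $V$ in two variables. Let $X$ be large, $T:=X/H$, $K:=Q/H$ and $|\alpha_k|\le1$. We consider
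\begin{equation}\label{eq:S}
\cS:=\sum_{k\equiv bq\ (N)}\alpha_k\,\omega(q)\,V\Big(\frac kK,\frac qQ\Big)\,S\Big(\Big(\frac{k-bq}{N}\Big)^2,1;q\Big)\,e\Big(\frac{kX}{Nq}\Big),
\end{equation}
where the sum is over both $k$ and $q$. For the modular group only $N=1$, $b=0$ is needed. Weil's bound gives
\begin{equation}\label{eq:weil}
\cS\ll KQ^{3/2+\epsilon}.
\end{equation}

\begin{proposition}\label{prop:kl}
Let $T=X^{1/2+h}$ with $\frac1{100}\le h\le\frac1{20}$, and let $Q\le H^2X^{-1/12}$. Then
$$ \cS\ll KQ\,X^{5/16+\epsilon}\,T^{1/8}. $$
\end{proposition}

Write $Q=X^{3/4+j}$. By \eqref{eq:weil} we may assume $j\ge h/4$. The hypothesis on $Q$ gives
\begin{equation}\label{eq:small}
K^2\le QX^{-1/12},\qquad K\le TX^{-1/12}.
\end{equation}
Put $M:=X^{1/2-5h/4+j}$, so that $M\le Q^2$.

Let $G=\SL_2(\Z)$, and let $G_\infty$ be its subgroup of upper unipotent matrices. For column vectors $\bv=(a,q)\in\R^2$ and $\br=(a_0,q_0)\in(\Z/N^2\Z)^2$ put
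\begin{align*}
\chi(k,\br)&:=\omega(q_0)\,\mathbf{1}_{k\equiv bq_0\ (N)}\,e\Big(\frac{(b^2q_0-2bk)a_0}{N^2}\Big),\\
\vartheta(\bv,\br)&:=\sum_k\alpha_k\,\chi(k,\br)\,V\Big(\frac kK,\frac qQ\Big)e\Big(\frac{k^2a}{N^2q}+\frac{kX}{Nq}\Big).
\end{align*}
Then $\vartheta$ is invariant under the diagonal action of $G_\infty$. With $\vartheta(\bv):=\vartheta(\bv,\bv)$ for $\bv\in\Z^2$, we have
$$ \cS=\sum_q\ \sideset{}{^*}\sum_{a\bmod q}\vartheta(a,q)\,e(\bar a/q). $$
Fix an even real $F\in C_c^\infty(\R)$ with $\widehat F\ge0$, and $\widehat F\ge1$ on $[-1,1]$. Define
$$ \cQ:=\sum_{\bv\in G_\infty\backslash\Z^2}\ \sum_{\sigma\in G_\infty\backslash G}\vartheta(\bv)\overline{\vartheta(\sigma\bv)}\,F\Big(\frac{Q^2c}{Mqq'}\Big), $$
where $c$ is the lower left entry of $\sigma$, and $q,q'$ are the second coordinates of $\bv,\sigma\bv$. Note that $\bv$ need not be primitive.

\begin{lemma}\label{lem:pos}
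We have $|\cS|^2\le Q^2M^{-1}\cQ$. The terms with $c=0$ contribute $O(X^\epsilon KQ^2)$ to $\cQ$.
\end{lemma}
\begin{proof}
Write $\bv=l(a_1,q_1)$ and $\sigma\bv=l(a_2,q_2)$, with primitive vectors $(a_i,q_i)$. For given classes of these vectors modulo $G_\infty$, the number $l^2c/(qq')$ runs once through $\bar a_1/q_1-\bar a_2/q_2+\Z$. Poisson summation gives
$$ \cQ=\sum_{l\ge1}\sum_{n\in\Z}\frac{Ml^2}{Q^2}\widehat F\Big(\frac{nMl^2}{Q^2}\Big)\Big|\sum_q\ \sideset{}{^*}\sum_{a\bmod q}\vartheta(la,lq)\,e(n\bar a/q)\Big|^2 , $$
and we keep the term $l=n=1$. The terms with $c=0$ give $\sum_q\sum_{a\bmod q}|\vartheta(a,q)|^2$. By orthogonality in $a$, this is $O(Q)$ times the number of $(q,k,k')$ with $q\mid k^2-k'^2$. That number is $O(QK+K^{2+\epsilon})$.
\end{proof}

Since $Q^2/M=KX^{5/8}T^{1/4}$, it suffices to prove $\cQ\ll X^\epsilon KQ^2$. The terms with $c<0$ are the conjugates of those with $c>0$. We split the latter by a smooth dyadic partition into sums $\cQ_C$ over $c\asymp C$, where $1\ll C\ll M$.

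\begin{lemma}\label{lem:dual}
Up to a negligible term,
$$ \cQ_C\ll\frac{Q^2}{CT}\sum_{1\le\ell\ll TC/Q}\frac{\sup|\cB|}{J}. $$
The supremum is over the forms $\cB$ of \S2 with $U=TC/(\ell Q)$ and $Z=K^2/(N^2C)$, and with $2N^{-3/2}T$ in place of $T$. In each of them $Z\ll TX^{-1/12}$.
\end{lemma}
\begin{proof}
After unfolding, $\sigma$ runs over $G_\infty\backslash G/G_\infty$ and $\bv$ over $\Z^2$. By Poisson summation the sum over $\bv$ is
$$ N^{-4}\sum_{\br}\sum_{\mathbf{m}\in\Z^2}\int_{\R^2}\vartheta(\bv,\br)\overline{\vartheta(\sigma\bv,\sigma\br)}\,F\Big(\frac{Q^2c}{Mqq'}\Big)e\Big(\frac{\mathbf{m}(\bv-\br)}{N^2}\Big)\ud\bv . $$
A row vector $\mathbf{m}\ne0$ is uniquely $(0,\ell)\gamma^{-1}$ with $\ell\ge1$ and $\gamma\in G/G_\infty$. For $\mathbf{m}=0$ take $\ell=0$ and $\gamma=1$. Put $\gamma':=\sigma\gamma$, and let $(u,v)$, $(u',v')$ be the bottom rows of $\gamma$, $\gamma'$. With $\bv=\gamma(y_1,y_2)$ we have
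$$ c=u'v-uv',\qquad y_2=(u'q-uq')/c,\qquad \mathbf{m}\bv=\ell y_2,\qquad \mathrm{d}\bv=\mathrm{d}q\ud q'/c . $$
For fixed $k,k'$ the phase of the integral is, up to a constant,
$$ \varphi(q,q')=\frac XN\Big(\frac kq-\frac{k'}{q'}\Big)+\frac1{N^2c}\Big(\ell u'q-\ell uq'+\frac{k^2q'}{q}+\frac{k'^2q}{q'}\Big). $$

Let $\ell=0$. In the variables $p=k'/q'$ and $z=kq'/(k'q)$ we have
$$ \varphi=\frac{Xp(z-1)}N+\frac{kk'}{N^2c}\Big(z+\frac1z\Big),\qquad Xp\asymp T. $$
Split the integral smoothly at $|z-1|\asymp X^{1/20}/T$. The outer part is negligible by integration in $p$. On the inner part \eqref{eq:small} gives $\partial_z\varphi\asymp T$, and the higher $z$-derivatives are $O(T^2X^{-1/6})$. So this part is negligible by integration in $z$.

Let $\ell\ge1$. By \eqref{eq:small}, the last two terms of $\varphi$ contribute $O(X^{-1/12}/c)$ to its gradient, which is small compared with $\ell\max(|u|,|u'|)/c$. Integration by parts therefore leaves only the terms with $u,u'\asymp U$. In particular $U\gg1$, so $C\gg Q/T$ and $Z\ll TX^{-1/12}$.

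Put $w=v/u$ and $w'=v'/u'$, so that $w-w'=c/(uu')$. The pairs $(\sigma,\gamma)$ correspond bijectively to the pairs $(w,w')$ modulo simultaneous integer translation. We may thus sum over $w\in[0,J)$ and all $w'$, and divide by $J$. The upper left entry $a_w$ of $\gamma$ satisfies $a_wv\equiv1\pmod u$ and $a/q=a_w/u-y_2/(uq)$, and likewise for $\gamma'$. Substitute $q=Qup/U$ and $q'=Qu'p'/U$. In the notation of \S2, the full phase becomes
$$ \frac{k^2a_w}{N^2u}-\frac{k'^2a_{w'}}{N^2u'}+\frac TN\Big(\frac{s^2}{p}-\frac{s'^2}{p'}+\frac{p-p'}{Nd}\Big)-Z\,\frac{p-p'}{d}\Big(\frac{s^4}{p}-\frac{s'^4}{p'}\Big). $$
The term of size $T$ has the single non-degenerate critical point $(p,p')=\sqrt{Nd}\,(s,s')$. As $Z/T=o(1)$, the implicit function theorem shows that the last two terms together have the critical value
$$ \frac{2T}{N^{3/2}}\frac{s-s'}{\sqrt d}-Z\,\frac{(s-s')(s^3-s'^3)}{d}+\frac{Z^2}{T}R(s,s',d), $$
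with $R$ tame. By (iii) the amplitude is $Q^2/(CT)$ times a weight in $(s,s',d,u/U,u'/U)$. We separate the last two variables by (ii). Finally we replace $\br$ by $\gamma\br$ and fix $\br$. The coefficients $\alpha_{w,k}=\alpha_k\chi(k,\gamma\br)$ then form at most $N^4$ different bounded sequences, as \S2 requires.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kl}]
Write $C=\kappa M$ with $\kappa\ll1$, and put $\Lambda:=T^2C/Q^2=\kappa X^{3h/4-j}$. Then
\begin{gather*}
\frac{U^2}{C}=\frac{\Lambda}{\ell^2},\qquad \frac{U^2}{T}\ll\frac1{\ell^2},\qquad \frac CT=\kappa X^{j-9h/4},\\
Z\asymp\frac{X^{j+13h/4}}{\kappa}=\frac{X^{4h}}{\Lambda},\qquad D\asymp X^{2j+h},\qquad \frac KU=\frac\ell\kappa X^{j+5h/4}=\frac{\ell X^{2h}}{\Lambda}.
\end{gather*}
By Proposition \ref{prop:bil} (1), the terms with $\ell>\Lambda$ in Lemma \ref{lem:dual} contribute
$$ \ll KQ^2\sum_{\ell>\Lambda}\frac{\Lambda+1}{\ell^2}\ll KQ^2 . $$

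If there are terms with $\ell\le\Lambda$, then $\Lambda\ge1$, so $X^j\ll X^{3h/4}$ and $X^{3h}\ll Z\ll X^{4h}$. Hence \eqref{eq:hyp} holds with $\theta:=X^{-j-3h/4}$. We have $\Lambda^2C/T=\kappa^3\theta$ and $D\theta^3\asymp X^{-j-5h/4}$. Since $j\ge h/4$,
$$ \frac1{\delta(\theta)}\ll X^{j+3h/4}+\kappa^{-1/3}X^{(2j+4h)/3}+\frac\ell\kappa X^{j+5h/4}\ll\frac\ell\kappa X^{j+5h/4}. $$
By Proposition \ref{prop:bil} (2), these terms contribute
$$ \ll X^\epsilon KQ^2\sum_\ell\frac{\Lambda}{\ell^2}\Big(\frac{C}{T\theta}\Big)^{1/2}\Big(\frac\ell\kappa\Big)^{1/4}=X^\epsilon KQ^2\kappa^{5/4}\sum_\ell\ell^{-7/4}. $$
Summing over $C$ gives $\cQ\ll X^\epsilon KQ^2$, and Lemma \ref{lem:pos} finishes the proof.
\end{proof}

\section{Proof of Main Theorem}

Call a function $f$ on $\SL_2(\Z/n\Z)$ \emph{stable} if it is invariant under conjugation by $\GL_2(\Z/n\Z)$. For $t>2$ let $\psi_f(t)$ be the sum of $f(\gamma)\log N(\gamma_0)$ over the classes $[\gamma]$ of trace $t$ in $\SL_2(\Z)$, where $\gamma_0$ is the primitive element underlying $\gamma$. Put $\Sigma(X):=\sum_{2<t\le X}\psi_f(t)$. By \cite[Theorem 1.2, Propositions 1.6 and 1.7]{AR2} there is a stable $f$ such that
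\begin{equation}\label{eq:match}
\Psi_\Gamma(x)=\Sigma(X)+O(x^{1/2+\epsilon}),\qquad X:=x^{1/2}+x^{-1/2}.
\end{equation}
For the modular group we take $f=1$.

We recall some facts on Zagier's series from \cite[\S2]{SY}. Let
$$ \cL(s,t):=\sum_{du^2=t^2-4}u^{1-2s}L(s,\chi_d),\qquad r_q(t):=\frac1q\sum_{k\bmod q}S(k^2,1;q)\,e\Big(\frac{kt}{q}\Big), $$
where $d$ runs over discriminants. Then $\cL(s,t)=\zeta(2s)\sum_qr_q(t)q^{-s}$, and this series has an Euler product. Write $t^2-4=d_0l^2$ with $d_0$ fundamental. The first formula shows that, for fixed $m$,
\begin{equation}\label{eq:fact}
\cL_m(s,t):=\sum_{(q,m)=1}\frac{r_q(t)}{q^s}=L(s,\chi_{d_0})\sum_{a\ge1}\frac{c_t(a)}{a^s},\qquad\text{where}\quad\sum_{a\ge1}\frac{|c_t(a)|}{a^{1/2+\epsilon}}\ll t^\epsilon .
\end{equation}

\begin{lemma}\label{lem:formula}
For stable $f$ there are periodic functions $\omega_m$ on $\Z$ such that
$$ \psi_f(t)=\sqrt{t^2-4}\ \sum_{m\mid n}\omega_m(t)\cL_m(1,t). $$
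\end{lemma}
\begin{proof}
By linearity we may assume that $f$ is a product of stable functions $f_p$ of level $p^{\nu}\,\|\,n$. By \cite{Sa}, the classes of trace $t$ whose quadratic form has content $u$ have total weight $2\sqrt dL(1,\chi_d)$, where $du^2=t^2-4$. Let $\gamma$ lie in such a class, let $i=v_p(u)$, and let $\varepsilon\in\{0,1\}$ have the parity of $d_i:=(t^2-4)/p^{2i}$. Then
$$ \gamma=\tfrac12(t-p^i\varepsilon)+p^iB, $$
where $B$ is an integral matrix of trace $\varepsilon$ and discriminant $d_i$, non-scalar modulo $p$. Such a $B$ is $\GL_2(\Z_p)$-conjugate to its companion matrix. So $f_p(\gamma)=f_p(t,i)$ depends only on $t$ and $i$.

It follows that $\psi_f(t)/(2\sqrt{t^2-4})$ is the Euler product of $\cL(1,t)$ with the factor at each $p\mid n$ replaced by
$$ \sum_if_p(t,i)\,p^{-i}\big(1-\chi_{d_i}(p)/p\big)^{-1}. $$
The sum is over the $i\ge0$ for which $d_i$ is a discriminant, and for $f_p=1$ it is the original factor. Each term is periodic in $t$. For $i>\nu$ we have $\gamma\equiv t/2\pmod{p^\nu}$, so $f_p(t,i)$ agrees with a periodic function $b_p(t)$ independent of $i$. Thus the new factor is $b_p(t)$ times the original one, plus a periodic function. Expanding the product over $p\mid n$ gives the lemma.
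\end{proof}

Let $N$ be a common period of the $\omega_m$ with $n\mid N$, and fix $m\mid n$. Take a smooth partition of unity $\sum_QV(q/Q)=1$ on $q\ge1$, with $Q$ running over the powers of $2$. Put
$$ R_Q(t):=\sum_{(q,m)=1}\frac{r_q(t)}{q}V\Big(\frac qQ\Big). $$
By Mellin inversion $\cL_m(1,t)=\sum_QR_Q(t)$.

\begin{lemma}\label{lem:R}
(1) For $t\asymp X$ we have $R_Q(t)\ll(XQ)^\epsilon X^{1/3}Q^{-1/2}$.

\noindent (2) For $X^{2/3}\le Q\le X$ we have $\sum_{t\asymp X}|R_Q(t)|^6\ll X^\epsilon$.

\noindent (3) Admitting the main theorem of \cite{OAI}, we have $R_Q(t)\ll(XQ)^\epsilon Q^{-1/8}$ for $t\asymp X$.
\end{lemma}
\begin{proof}
For (1), write $R_Q(t)$ as a Mellin integral of \eqref{eq:fact} on $\Re s=1/2+\epsilon$. There we have the Weyl bound $L(s,\chi_{d_0})\ll|s|^{O(1)}d_0^{1/6+\epsilon}$ of \cite{CI,PY}. For (3), use the line $\Re s=7/8+\epsilon$. There the absence of zeros gives $L(s,\chi_{d_0})\ll(|s|d_0)^\epsilon$ by Littlewood's classical argument; see \cite[Lemma 1]{By}.

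For (2), which follows \cite{Ka}, put $A_t(Y):=\sum_q\chi_{d_0}(q)V(q/Y)/q$. By \eqref{eq:fact},
$$ R_Q(t)=\sum_a\frac{c_t(a)}aA_t(Q/a)\ll X^\epsilon\sup_{Y\le Q}\,(Y/Q)^{1/2}|A_t(Y)| . $$
Heath-Brown's inequality \cite[Corollary 3]{HB} states that
$$ \sum_\chi\Big|\sum_{q\le L}a_q\chi(q)\Big|^2\ll(PL)^\epsilon(P+L)L\max|a_q|^2, $$
where $\chi$ runs over the primitive real characters of conductor at most $P$. By the theory of Pell's equation, each $d_0$ comes from $O(\log X)$ values of $t$. Restrict $Y$ to a dyadic range and remove the supremum by Mellin inversion. The inequality, applied to the cube of the resulting Dirichlet polynomial, gives $X^\epsilon(Y/Q)^3(X^2+Y^3)Y^{-3}\ll X^\epsilon$.
\end{proof}

We now prove Theorem \ref{thm:main}. Put $\lambda=1/184$ in case (1) and $\lambda=1/296$ in case (2). We shall show that
\begin{equation}\label{eq:goal}
\Sigma(X)=X^2+O(X^{11/8+\lambda+\epsilon}).
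\end{equation}
Fix a Schwartz function $\rho$ such that $\widehat\rho=1$ on $[-1,1]$ and $\widehat\rho=0$ outside $[-2,2]$. Put $E(y):=\int_y^\infty\rho$ and $H_0:=X^{49/100}$.

We start with the smoothed count. By \cite[\S2, Lemma 5.2 and Theorem 1.7]{AR1}, in the form recalled in \cite[\S3]{AR3}, the difference $\Sigma(X)-x$ is $O(x^{2/3+\epsilon})$ plus a fixed finite linear combination of sums
$$ \Re\sum_{0\le t_j\le x^{1/3}}\frac{x^{1/2+it_j}}{1/2+it_j},\qquad\text{where}\quad\sum_{0\le t_j\le Y}x^{it_j}\ll Y^{5/4}x^{1/8+\epsilon}\quad(1\le Y\le x^{1/2}). $$
The $t_j$ are the spectral parameters of a congruence subgroup with a character, and the cutoff $x^{1/3}$ may be changed by a bounded factor. Replace $X$ by $X+H_0v$ and integrate against $\rho(v)$, smoothly truncated to $|v|\le X^\epsilon$. The terms with $t_j>X^{1+\epsilon}/H_0$ are negligible by integration by parts. The others are $O(X^{3/2+\epsilon}H_0^{-1/4})$ by partial summation. The moments of $\rho$ of positive order vanish, so
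\begin{equation}\label{eq:smooth}
\sum_t\psi_f(t)E\Big(\frac{t-X}{H_0}\Big)=\int\rho(v)\,\Sigma(X+H_0v)\ud v=X^2+O(X^{11/8+1/400+\epsilon}).
\end{equation}
This error is acceptable, since $1/400<\lambda$.

With $H\asymp1$ in place of $H_0$, the left side of \eqref{eq:smooth} is $\Sigma(X)+O(X^{1+\epsilon})$. We pass between the two scales dyadically. The function $W(y):=E(y)-E(y/2)$ is Schwartz, and $\widehat W$ is supported in $1/2\le|\xi|\le2$. Apply Lemma \ref{lem:formula}, and replace $\sqrt{t^2-4}$ by $X$ at a cost $O(X^{1+\epsilon})$. Then \eqref{eq:goal} reduces to showing, for $1\le H\le H_0$ and $b\bmod N$, that
$$ \sum_QS(H,Q)\ll X^{3/8+\lambda+\epsilon},\qquad S(H,Q):=\sum_{X/2\le t\le2X}W\Big(\frac{t-X}{H}\Big)e\Big(\frac{bt}{N}\Big)R_Q(t). $$

By Lemma \ref{lem:R} (1), the terms with $Q>H^2X^{-1/12}$ contribute $O(X^{3/8+\epsilon})$. For each of the remaining $O(\log X)$ values of $Q$, we extend the sum to all $t\in\Z$ with a negligible error. Poisson summation turns it into
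$$ H\sum_{(q,m)=1}\frac{V(q/Q)}{q^2}\sum_{k\equiv bq\ (N)}\widehat W\Big(-\frac{Hk}{Nq}\Big)S\Big(\Big(\frac{k-bq}{N}\Big)^2,1;q\Big)e\Big(\frac{kX}{Nq}\Big). $$
Here $|k|\asymp K$. The part with $k>0$ is $(KQ)^{-1}$ times a sum \eqref{eq:S}, and so is the conjugate of the part with $k<0$. Write $H=X^{1/2-h}$, so that $h\ge1/100$. There are three cases.
\begin{itemize}
\item If $Q\le X^{3/4+2\lambda}$, then \eqref{eq:weil} gives $S(H,Q)\ll X^{3/8+\lambda+\epsilon}$.
\item If $h\le8\lambda$, then Proposition \ref{prop:kl} gives $S(H,Q)\ll X^{3/8+h/8+\epsilon}\le X^{3/8+\lambda+\epsilon}$.
\item Suppose $Q>X^{3/4+2\lambda}$ and $h>8\lambda$. For $\lambda=1/184$, H\"older's inequality and Lemma \ref{lem:R} (2) give $S(H,Q)\ll X^\epsilon H^{5/6}\le X^{35/92+\epsilon}$. For $\lambda=1/296$, Lemma \ref{lem:R} (3) gives $S(H,Q)\ll X^\epsilon HQ^{-1/8}\le X^{14/37+\epsilon}$. In both cases the exponent is $3/8+\lambda+\epsilon$.
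\end{itemize}
This proves \eqref{eq:goal}. By \eqref{eq:match} we obtain $\Psi_\Gamma(x)=x+O(x^{11/16+\lambda/2+\epsilon})$, and
$$ \frac{11}{16}+\frac1{368}=\frac{127}{184},\qquad \frac{11}{16}+\frac1{592}=\frac{51}{74}. $$
The non-primitive classes contribute $O(x^{1/2+\epsilon})$ to $\Psi_\Gamma(x)$, so partial summation gives the estimate for $\pi_\Gamma(x)$. \qed

\end{document}
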